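\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage{hyperref}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TC}{\mathsf{TC}^0}
\newcommand{\AC}{\mathsf{AC}^0}
\newcommand{\NC}{\mathsf{NC}}
\newcommand{\PP}{\mathfrak{P}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qcount}{\ensuremath{\mathbb{Q}\textsc{Count}}}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Mea}{Mea}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\poly}{poly}

\begin{document}

\title{A Constant-Depth Algorithm for Irreducibility over the Rationals based on Root Counting modulo Small Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
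\maketitle

\begin{abstract}
We show that irreducibility over $\QQ$ of an integer polynomial, given by its list of coefficients, can be decided by uniform threshold circuits of constant depth and polynomial size. The problem is complete for $\TC$. In particular, it lies in $\NC$ and in logarithmic space. The best previous bound was the polynomial time bound of Lenstra, Lenstra and Lov\'asz (1982), and membership in $\NC$ was a long-standing open question.

The same circuits count the irreducible factors of each multiplicity. We also obtain $\TC$ tests for normality of a number field, for the Galois group to contain the alternating group, and for rational and absolute irreducibility in any fixed number of variables. For sparse polynomials of polynomial degree in arbitrarily many variables, the last two tests are randomized. If the Galois group is abelian, we compute the factors themselves in $\NC$. Finding the factors of an arbitrary polynomial in $\NC$ remains open.

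No lattice reduction is used. Following Weinberger (1984), we average the number of roots modulo small primes. The analysis rests on the zero-free half-plane for all Dedekind zeta functions that was obtained in 2026 by Cureton and Thorner, building on work of OpenAI. We use that result as a black box.
\end{abstract}

\section{Introduction}

Deciding whether a polynomial with integer coefficients is irreducible is one of the basic tasks of computer algebra. It has been known to be solvable in polynomial time since the work of Lenstra, Lenstra and Lov\'asz~\cite{LLL}. In the following years, many neighboring problems were shown to be in $\NC$, that is, solvable in polylogarithmic time with polynomially many processors. Examples are greatest common divisors of polynomials~\cite{BGH}, absolute irreducibility~\cite{Kal85,BCGW}, and the approximation of complex roots~\cite{Neff}. Factorization over $\QQ$ resisted these efforts, even in its decision version, and it appears among the open problems of Greenlaw, Hoover and Ruzzo~\cite[Appendix~B.5]{GHR}. The obstacle is that the known unconditional polynomial time algorithms go through lattice reduction. For that task no $\NC$ algorithm is known even in dimension two, where it contains the greatest common divisor of two integers.

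In this paper, we settle the decision problem. Our algorithm, denoted by \qcount, does not look for a factor. It evaluates the polynomial at all residues modulo all primes up to a polynomial bound, and it returns the average number of roots, rounded to the nearest integer. All evaluations are independent of each other, and the algorithm has constant depth.

We state at the outset what we take from others. The idea of counting factors by this average is due to Weinberger~\cite{Wei}, who obtained a sequential algorithm under the Generalized Riemann Hypothesis (GRH). In place of GRH, we use the recent theorem that all Dedekind zeta functions have a common zero-free half-plane (Theorem~\ref{thm:zerofree}). Given these two ingredients, the proof of our first result is short. Theorem~\ref{thm:zerofree} is so far available in preprints only, and we do not reprove it. All our upper bounds depend on it. They would equally follow from GRH, and we have not found them stated even under that hypothesis.

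\subsection{Overview of the Algorithm and Main Results}\label{sec:results}

We consider a polynomial
\begin{equation}\label{eq:f}
f(x)=\sum_{i=0}^n a_ix^i\in\ZZ[x],\qquad n\ge1,\quad a:=a_n\ne0,\quad |a_i|<2^\tau\text{ for all }i,
\end{equation}
whose coefficients are given in binary. Rational coefficients reduce to this case by multiplying with the product of the denominators. The Galois group permutes the distinct roots of $f$, and its orbits correspond to the irreducible factors. For all but a few primes $p$, the roots of $f$ modulo $p$ correspond to the fixed points of a Frobenius element. The average number of fixed points in a permutation group is the number of orbits. Since the latter is an integer, it suffices to know the average up to an error of $1/4$, and the zero-free half-plane guarantees this accuracy after $(n\tau)^{O(1)}$ primes. This leads to our main result.

\begin{theorem*}
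Let $f$ be a polynomial as in~(\ref{eq:f}). The number of irreducible factors of $f$ over $\QQ$ of each multiplicity can be computed in uniform $\TC$. Deciding irreducibility over $\QQ$ is complete for uniform $\TC$ under $\AC$ reductions.
\end{theorem*}

Higher moments of the number of roots count orbits on tuples of roots. In this way, we decide in $\TC$ whether $f$ stays irreducible over a given number field, whether it defines a normal field, and whether its Galois group contains $A_n$; see Corollary~\ref{cor:galois}.

In several variables, the absolutely irreducible factors play the role of the roots. Their behavior under Frobenius can be read off from the number of points on the hypersurface $f=0$.

\begin{theorem*}
For polynomials in a fixed number of variables, given by their lists of coefficients, the following tasks are in uniform $\TC$: counting the distinct irreducible factors over $\QQ$, deciding irreducibility over $\QQ$, and deciding absolute irreducibility. For polynomials in any number of variables, given by their nonzero terms with exponents in unary, these tasks are in randomized uniform $\TC$.
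\end{theorem*}

We do not know how to find the factors of an arbitrary polynomial in $\NC$. We can do so for abelian Galois groups. This class contains the products of Swinnerton-Dyer polynomials, which have many factors modulo every prime and are the standard hard inputs for factoring without lattice reduction.

\begin{theorem*}
There is an $\NC$ algorithm that decides whether a polynomial $f$ as in~(\ref{eq:f}) has an abelian Galois group and, if so, computes its irreducible factors over $\QQ$.
\end{theorem*}

\subsection{Related Work}

We concentrate on work that counts points modulo primes and on parallel algorithms.

Weinberger~\cite{Wei} showed under GRH that the number of irreducible factors can be found in polynomial time by counting roots modulo small primes. Counting solutions modulo primes is also the basis of Koiran's Arthur--Merlin protocol for Hilbert's Nullstellensatz~\cite{Koi}, for which Rojas~\cite{Roj} observed that hypotheses weaker than GRH suffice. Garg, Oliveira and Saxena~\cite{GOS} combine this approach with Lang--Weil estimates and with Kaltofen's effective Noether forms~\cite{Kal95} in order to test, under GRH, primality of certain ideals in the polynomial hierarchy. Our Lemma~\ref{lem:multi} uses the same two tools, but it needs bounds that are polynomial in the degree and in the number of variables.

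The closest recent work is due to Cao, Gao, Huang and Nie~\cite{CGHN}. They study sparse univariate polynomials with exponents in binary, prove an $\mathsf{NP}$-hardness result for irreducibility testing, and place the problem in $\mathsf{PP}$. Their statistic counts roots modulo primes and gives extra weight to multiple roots. It is essentially the one that we use in Section~\ref{sec:algorithm}, and our first upper bound can be regarded as the dense counterpart of theirs.

Absolute irreducibility of bivariate polynomials is in $\NC$ by a result of Kaltofen~\cite{Kal85}. Bajaj, Canny, Garrity and Warren~\cite{BCGW} compute the number and the degrees of the absolute factors in $\NC$, and in randomized $\NC$ for sparse polynomials in many variables. For the irreducibility test, we lower these bounds to constant depth. Over $\QQ$, the known bounds in several variables were polynomial time, with randomization if the number of variables is not fixed~\cite{vzG}. Andrews and Wigderson~\cite{AW} gave constant-depth arithmetic circuits for resultants, greatest common divisors and square-free decomposition. These are identities in the coefficients, valid over any field of characteristic zero, whereas irreducibility over $\QQ$ is an arithmetic property.

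Polynomial time tests for abelian Galois groups and for Galois groups containing $A_n$ are described in Lenstra's survey~\cite[Section~3]{Len}. They rely on factorization over number fields. We take from there the use of sixfold transitivity. The idea of computing automorphisms of an abelian number field by lifting Frobenius maps $p$-adically is due to Acciaro and Kl\"uners~\cite{AK}. We apply it to a reducible polynomial, and for all small primes at once.

Finally, OpenAI~\cite{OAI} obtained the zero-free half-plane $\Re s>7/8$ for Dirichlet $L$-functions and for finite-order Hecke $L$-functions over $\QQ(\sqrt{-3})$. Cureton and Thorner~\cite{CT} obtained a half-plane for all number fields; see also Liu~\cite{Liu}. Frei, Sofos and Widmer~\cite{FSW} derive an effective Chebotarev theorem from such a half-plane. We only need the corresponding prime ideal theorem, and we include its standard proof.

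\subsection{Structure of the Paper and Reading Guide}

Section~\ref{sec:definitions} fixes the notation. Section~\ref{sec:orbits} contains all the analytic number theory that we need, and a reader interested in the algorithms may read only the summary at its beginning. The algorithm \qcount{} is given in Section~\ref{sec:algorithm}, and its complexity is determined in Section~\ref{sec:complexity}. Sections~\ref{sec:multi} and~\ref{sec:abelian} treat several variables and abelian Galois groups, and they can be read independently of each other. Section~\ref{sec:conclusion} discusses what remains open. The proof of the prime ideal theorem is deferred to the appendix.

\section{Definitions and a Discriminant Bound}\label{sec:definitions}

We use the following notation and facts.
\begin{itemize}
\item $\log$ is the binary and $\ln$ the natural logarithm. The letter $p$ always denotes a prime, and $\pi(X)$ is the number of primes $p\le X$. By Chebyshev's bound, $\pi(X)=\Omega(X/\ln X)$.
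\item A polynomial is \emph{irreducible} over a field if it is not constant and not a product of two non-constant polynomials over that field. Factors are counted up to constant multiples.
\item For a number field $K$, we write $n_K$ for its degree, $d_K$ for the absolute value of its discriminant, and $\zeta_K$ for its Dedekind zeta function. Further, $\pi_K(X)$ is the number of prime ideals of $K$ whose norm is a \emph{prime} $p\le X$.
\item A polynomial $G\in\ZZ[T]$ is \emph{$(s,h)$-bounded}, where $s,h\ge1$, if it is monic and square-free, its degree is at most $s$, and all its complex roots have modulus at most $2^h$. We allow $G=1$. We write $Z(G)$ for the set of its complex roots and $\rho_G(p)$ for the number of its distinct roots in $\FF_p$.
\item $\TC$ is the class of functions computed by DLOGTIME-uniform circuits of constant depth and polynomial size with majority gates. It is closed under composition and under running polynomially many uniformly indexed computations in parallel. It contains iterated addition, iterated multiplication, and division with remainder of binary integers~\cite{HAB}. Its decision problems lie in $\NC^1$ and in logarithmic space. A \emph{randomized} circuit receives additional random bits and errs with probability at most $1/3$.
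\end{itemize}

Let $G\ne1$ be $(s,h)$-bounded. Its discriminant is a nonzero integer and, up to sign, a product of fewer than $s^2$ differences of roots. Hence
\begin{equation}\label{eq:disc}
\log|\Disc G|\le(h+1)s^2 .
\end{equation}
The right side also bounds the number of primes that divide $\Disc G$. Let $K_1,\dots,K_r$ be the number fields defined by the irreducible factors of $G$. Each $d_{K_j}$ divides the discriminant of the corresponding factor, and the product of these discriminants divides $\Disc G$. Therefore
\begin{equation}\label{eq:fielddisc}
\sum_{j=1}^r\bigl(n_{K_j}+\ln d_{K_j}\bigr)\le s+(h+1)s^2 .
\end{equation}

\section{Counting Orbits with Small Primes}\label{sec:orbits}

The later sections use only the following two facts.
\begin{itemize}
\item Let $G_1,\dots,G_k$ be $(s,h)$-bounded, with $k$ fixed. The average of $\rho_{G_1}(p)\cdots\rho_{G_k}(p)$ over the primes up to a polynomial in $s$ and $h$ is within $1/4$ of the number of Galois orbits on $Z(G_1)\times\dots\times Z(G_k)$. This stays true if the values at polynomially many primes are wrong; see Theorem~\ref{thm:orbits}.
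\item In every number field $K\ne\QQ$, some prime of size polynomial in $n_K+\ln d_K$ does not split completely, even after polynomially many primes are excluded; see Corollary~\ref{cor:nonsplit}.
\end{itemize}

\subsection{The Prime Ideal Theorem}

\begin{theorem}[Cureton and Thorner~\cite{CT}; see also~\cite{Liu}]\label{thm:zerofree}
There is a constant $\theta$ with $1/2\le\theta<1$ such that, for every number field $K$, the function $\zeta_K(s)$ has no zeros with $\Re s>\theta$.
\end{theorem}

Cureton and Thorner obtain $\theta=31/32$. The value only affects the exponents of our polynomial bounds. What matters is that $\theta$ does not depend on $K$. We put $\delta:=(1-\theta)/4$.

\begin{lemma}\label{lem:pit}
There is a constant $c$ such that, for every number field $K$ and every $X\ge2$,
\[
|\pi_K(X)-\pi(X)|\le c\cdot(n_K+\ln d_K)\cdot X^{1-\delta}.
\]
\end{lemma}

\begin{proof}
See Appendix~\ref{app:pit}.
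\end{proof}

\begin{corollary}\label{cor:nonsplit}
There is a constant $C_0$ with the following property. Let $M\ge2$, let $K\neq\QQ$ be a number field with $n_K\le M$ and $\ln d_K\le M$, and let $S$ be a set of at most $M$ primes. Then some prime $p\le M^{C_0}$ outside $S$ does not split completely in $K$.
\end{corollary}

\begin{proof}
Otherwise $\pi_K(X)\ge2(\pi(X)-M)$ for $X=M^{C_0}$. Lemma~\ref{lem:pit} then gives $\pi(X)\le2M+2cMX^{1-\delta}$, which contradicts Chebyshev's bound if $C_0$ is large enough.
\end{proof}

\subsection{Averages of Root Counts}

\begin{theorem}\label{thm:orbits}
For each $k\ge1$, there is an integer $C_k$ with the following property. Let $G_1,\dots,G_k$ be $(s,h)$-bounded, and let $t$ be the number of orbits of $\Gal(\overline\QQ/\QQ)$ on $Z(G_1)\times\dots\times Z(G_k)$. Let $\nu$ be a function from the primes to $[0,s^k]$ such that
\[
\nu(p)=\rho_{G_1}(p)\cdots\rho_{G_k}(p)
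\]
for all but at most $E$ primes. If $M\ge\max(2,s,h,E)$ and $X\ge M^{C_k}$, then
\[
\Bigl|\frac1{\pi(X)}\sum_{p\le X}\nu(p)-t\Bigr|\le\frac14 .
\]
\end{theorem}

\begin{proof}
If some $G_i$ equals $1$, then $t=0$ and the sum is at most $Es^k$, so the claim is clear. We assume that this is not the case.

Let first $k=1$ and $G:=G_1$. Then $t$ is the number of irreducible factors of $G$. Let $K_1,\dots,K_t$ be the fields that they define. If $p\nmid\Disc G$, then the factors are square-free and pairwise coprime modulo $p$. By the Dedekind--Kummer theorem, $\rho_G(p)$ is then the total number of prime ideals of norm $p$ in $K_1,\dots,K_t$. For an arbitrary $p$, both this total and $\nu(p)$ lie in $[0,s]$. With~(\ref{eq:disc}), we obtain
\[
\Bigl|\sum_{p\le X}\nu(p)-\sum_{j=1}^t\pi_{K_j}(X)\Bigr|\le s\cdot\bigl(E+(h+1)s^2\bigr).
\]
Lemma~\ref{lem:pit} and~(\ref{eq:fielddisc}) now yield
\[
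\Bigl|\sum_{p\le X}\nu(p)-t\,\pi(X)\Bigr|=O(M^4X^{1-\delta}).
\]
After division by $\pi(X)$, the error is $O(M^4X^{-\delta}\ln X)$. This is at most $1/4$ for all $X\ge M^{C_1}$ if $C_1$ is large enough.

For general $k$, let $\Omega:=Z(G_1)\times\dots\times Z(G_k)$. For $\gamma=(\gamma_1,\dots,\gamma_k)\in\Omega$ and an integer $u$, put
\[
\ell(\gamma):=\gamma_1+u\gamma_2+\dots+u^{k-1}\gamma_k .
\]
Two different tuples have the same image for at most $k-1$ values of $u$. So we can fix $u\in\{1,\dots,ks^{2k}\}$ such that $\ell$ is injective on $\Omega$. The polynomial $H:=\prod_{\gamma\in\Omega}(T-\ell(\gamma))$ has integer coefficients. It is $(s^k,h')$-bounded with $h'=h+O_k(1+\log s)$, and the Galois group has $t$ orbits on $Z(H)$.

Suppose that $p\nmid\Disc H$, and fix a prime ideal $\PP$ above $p$ in the splitting field of $G_1\cdots G_k$. The numbers $\ell(\gamma)$ are distinct modulo $\PP$. Varying one coordinate of $\gamma$ shows that the roots of each $G_i$ are distinct modulo $\PP$ as well. The map $z\mapsto z^p$ permutes the reduced roots of each $G_i$, so it permutes $\Omega$, and it commutes with $\ell$. Hence the reduction of $\ell(\gamma)$ lies in $\FF_p$ if and only if the reductions of all $\gamma_i$ do. This shows that $\rho_H(p)=\rho_{G_1}(p)\cdots\rho_{G_k}(p)$.

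Thus $\nu(p)=\rho_H(p)$ for all but $E+(h'+1)s^{2k}$ primes. The case $k=1$, applied to $H$ with $M^{O_k(1)}$ in place of $M$, completes the proof.
\end{proof}

\section{\texorpdfstring{\qcount}{QCount}: An Algorithm for Counting Factors}\label{sec:algorithm}

\subsection{Roots and Their Multiplicities}\label{sec:roots}

Let $f$ be as in~(\ref{eq:f}), and put
\[
\hat f(T):=a^{n-1}f(T/a),\qquad M:=4\tau n^2 .
\]
The polynomial $\hat f$ is monic and has integer coefficients. Its roots are the numbers $az$ with $f(z)=0$, and they have modulus less than $2^{\tau+1}$ by Cauchy's bound. We write
\begin{equation}\label{eq:sqfree}
\hat f=\prod_{e=1}^nG_e^{\,e},\qquad G:=\prod_{e=1}^nG_e,
\end{equation}
where the $G_e$ are monic, square-free and pairwise coprime. By Gauss's lemma, $G$ and all $G_e$ have integer coefficients, so they are $(n,\tau+1)$-bounded. The number $r_e$ of irreducible factors of $f$ of multiplicity $e$ equals the number of Galois orbits on $Z(G_e)$. The algorithm \qcount{} never computes the decomposition~(\ref{eq:sqfree}).

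If $p\nmid a$, we define $\nu_e(p)$ to be the number of $b\in\FF_p$ that are roots of multiplicity exactly $e$ of $f$ modulo $p$. If $p\mid a$, we put $\nu_e(p):=0$. Further, $\nu_f(p):=\sum_e\nu_e(p)$. All these numbers lie in $[0,n]$.

\begin{lemma}\label{lem:local}
For all but at most $M$ primes $p$, we have $\nu_f(p)=\rho_G(p)$ and $\nu_e(p)=\rho_{G_e}(p)$ for all $e$.
\end{lemma}

\begin{proof}
By~(\ref{eq:disc}), at most $\tau+(\tau+2)n^2\le M$ primes divide $a\cdot\Disc G$. Let $p$ be any other prime. The map $b\mapsto ab$ is a bijection from the roots of $f$ in $\FF_p$ to those of $\hat f$, and it preserves multiplicities. Since $G$ is square-free modulo $p$, the roots of $\hat f$ of multiplicity $e$ in $\FF_p$ are exactly the roots of $G_e$.
\end{proof}

\subsection{The Algorithm}

The multiplicity of a root is detected by the Taylor coefficients of $f$ at that root; see Algorithm~\ref{alg:count}.

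\begin{algorithm}[t]
\DontPrintSemicolon
\SetKwInOut{Input}{Input}\SetKwInOut{Output}{Output}
\Input{A polynomial $f$ as in~(\ref{eq:f}) and an integer $X\ge(4\tau n^2)^{C_1}$.}
\Output{For $e=1,\dots,n$, the number of irreducible factors of $f$ over $\QQ$ that have multiplicity $e$.}
\BlankLine
\ForEach{prime $p\le X$ with $p\nmid a$ and each $b\in\{0,\dots,p-1\}$, in parallel}{
  Compute $c_j:=\sum_{i=j}^n\binom ij a_ib^{i-j}$ for $j=0,\dots,n$.\;
  Let $e(p,b)$ be the least $j$ with $p\nmid c_j$.\;
}
\ForEach{$e=1,\dots,n$, in parallel}{
  Let $S_e$ be the number of pairs $(p,b)$ with $e(p,b)=e$.\;
  \Return the integer nearest to $S_e/\pi(X)$.\;
}
\caption{\qcount}\label{alg:count}
\end{algorithm}

\begin{theorem}\label{thm:correct}
The algorithm \qcount{} returns $r_1,\dots,r_n$. The polynomial $f$ is irreducible over $\QQ$ if and only if the output is $(1,0,\dots,0)$.
\end{theorem}

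\begin{proof}
We have $f(b+y)=\sum_jc_jy^j$ and $c_n=a$. So $e(p,b)$ is well defined, and it is the multiplicity of $b$ as a root of $f$ modulo $p$. Hence $S_e=\sum_{p\le X}\nu_e(p)$. By Lemma~\ref{lem:local}, we may apply Theorem~\ref{thm:orbits} with $k=1$, $s=n$, $h=\tau+1$ and $E=M$ to the polynomial $G_e$. It gives $|S_e/\pi(X)-r_e|\le1/4$. The last claim follows from the definition of the $r_e$.
\end{proof}

\section{Complexity Analysis}\label{sec:complexity}

We first bound the depth of \qcount{} and then show that the bound is the right one.

\subsection{Constant Depth}

\begin{theorem}\label{thm:tc0}
The numbers $r_1,\dots,r_n$ can be computed in $\TC$. In particular, irreducibility over $\QQ$ is decidable in $\TC$.
\end{theorem}

\begin{proof}
Let $N$ be the input length. Since $n,\tau\le N$, we may take $X:=(4N^3)^{C_1}$, which depends on $N$ only. The circuit has one block for each of the polynomially many triples $(p,b,j)$ of integers with $2\le p\le X$, $0\le b<p$ and $0\le j\le N$.

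The degree and the leading coefficient of $f$ are found by scanning for the last nonzero coefficient. Primality of $p$ is tested by trying all divisors in parallel. The numbers $b^{i-j}$ and $\binom ij$ have polynomially many bits and are obtained by iterated multiplication and division. So $c_j$ is an iterated sum of products, and the tests $p\mid a$ and $p\mid c_j$ are divisions. Selecting the least $j$ is a Boolean operation of constant depth. Finally, $S_e$ and $\pi(X)$ are sums of polynomially many bits, and rounding their quotient is one more division. We have composed a constant number of $\TC$ operations.
\end{proof}

The same circuits yield information on the Galois group.

\begin{corollary}\label{cor:galois}
The following tasks are in $\TC$.
\begin{itemize}
\item[(a)] Given $f$ and an irreducible $g\in\ZZ[x]$ with a root $\alpha$, count the distinct irreducible factors of $f$ over $\QQ(\alpha)$, and decide whether $f$ is irreducible over $\QQ(\alpha)$.
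\item[(b)] Given an irreducible $f$ with a root $z$, decide whether $\QQ(z)/\QQ$ is normal.
\item[(c)] Given an irreducible $f$ of degree $n$, decide whether its Galois group contains $A_n$.
\end{itemize}
\end{corollary}

\begin{proof}
Enlarge the exponent of $X$ as required by Theorem~\ref{thm:orbits}. By Lemma~\ref{lem:local}, the rounded average of $\nu_g(p)\nu_f(p)$ is the number of Galois orbits on the pairs consisting of a root of $g$ and a root of $f$. The Galois group is transitive on the roots of $g$. So this is the number of orbits of the stabilizer of $\alpha$ on the roots of $f$, which is the count in~(a). The polynomial $f$ is irreducible over $\QQ(\alpha)$ if and only if this count is $1$ and $f$ is square-free, and the latter is decided by Theorem~\ref{thm:tc0}. For~(b), take $g=f$ and test whether the count is $n$.

For~(c), we may assume that $n\ge3$. Put $k:=\min(6,n-2)$. A permutation group of degree $n$ contains $A_n$ if and only if it is $k$-transitive. Indeed, $A_n$ is $(n-2)$-transitive, and an $(n-2)$-transitive group has order at least $n!/2$. Moreover, every $6$-transitive finite group is alternating or symmetric, by the classification of finite simple groups~\cite{Cam}. A group is $k$-transitive if and only if its number of orbits on $k$-tuples equals the number of partitions of a $k$-element set. This number of orbits is the rounded average of $\nu_f(p)^k$.
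\end{proof}

\subsection{Hardness}

The lower bound is elementary and does not depend on Theorem~\ref{thm:zerofree}.

\begin{theorem}\label{thm:hard}
Deciding irreducibility over $\QQ$ is hard for $\TC$ under uniform $\AC$ reductions with oracle gates.
\end{theorem}

\begin{proof}
It suffices to decide, for bits $b_1,\dots,b_n$ with sum $\sigma$, whether $\sigma\ge n/2$. Let $q$ be the least prime larger than $n$. For $k=1,\dots,n$, consider
\[
f_k(x):=(q-k)\,x^{n+1}+\sum_{i=1}^nb_ix^i-q .
\]
Apart from the bits $b_i$, the coefficients have $O(\log n)$ bits and do not depend on the input. So all $f_k$ can be written down in uniform $\AC$.

If $k=\sigma$, then $f_k(1)=0$, and $f_k$ is reducible. If $k>\sigma$, then $|f_k(z)+q|\le q-k+\sigma<q$ for $|z|\le1$, so all roots of $f_k$ have modulus larger than $1$. A non-constant integer polynomial with this property has a constant coefficient of modulus larger than $1$. Since $f_k(0)=-q$ and $q$ is prime, $f_k$ is not a product of two such polynomials, and it is irreducible by Gauss's lemma. Hence $\sigma\ge n/2$ if and only if $f_k$ is reducible for some $k\ge n/2$.
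\end{proof}

Theorems~\ref{thm:tc0} and~\ref{thm:hard} together prove the first theorem of Section~\ref{sec:results}.

\section{Several Variables}\label{sec:multi}

In this section, $f\in\ZZ[x_1,\dots,x_m]$ is non-constant, $m\ge2$, the total degree is at most $n$, and the coefficients have modulus less than $2^\tau$. We write $\poly$ for any quantity that is bounded by a fixed polynomial in $m$, $n$ and $\tau$. Let $N(p)$ be the number of zeros of $f$ in $\FF_p^m$, and let $N_1(p)$ be the number of those zeros at which the gradient of $f$ does not vanish. We use three known results.
\begin{itemize}
\item[(N)] For $d,m\ge2$, there is a finite set of integer polynomials $\Phi$ in the coefficients of a polynomial $F$ of degree at most $d$ in $m$ variables such that, over any field, $F$ is absolutely irreducible of degree $d$ if and only if some $\Phi(F)$ is nonzero. The degrees of the $\Phi$ and the logarithms of their $1$-norms are polynomial in $d$ and $m$~\cite[Theorem~7]{Kal95}.
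\item[(W)] The number of zeros in $\FF_p^m$ of an absolutely irreducible polynomial of degree $d$ over $\FF_p$ differs from $p^{m-1}$ by at most $6d^5p^{m-3/2}$~\cite[Theorem~5.2]{CM}.
\item[(B)] Two coprime polynomials of degree at most $n$ over $\overline\FF_p$ have at most $n^2p^{m-2}$ common zeros in $\FF_p^m$. This follows from B\'ezout's inequality; see~\cite[Section~2]{CM}.
\end{itemize}

\subsection{From Factors to Roots}

Let $a$ be the leading coefficient of $f$ in the lexicographic order. Let $F_1,\dots,F_s$ be the distinct absolutely irreducible factors of $f$, each scaled to have leading coefficient $a$. Then $s\le n$ and
\begin{equation}\label{eq:absolute}
f=a\prod_{j=1}^s(F_j/a)^{e_j}
\end{equation}
with positive integers $e_j$. The Galois group permutes the $F_j$, and its orbits correspond to the irreducible factors of $f$ over $\QQ$. The following lemma replaces the $F_j$ by the roots of a univariate polynomial.

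\begin{lemma}\label{lem:multi}
There are distinct algebraic integers $\gamma_1,\dots,\gamma_s$, which the Galois group permutes in the same way as $F_1,\dots,F_s$, with the following properties. The polynomials
\[
G:=\prod_{j=1}^s(T-\gamma_j)\qquad\text{and}\qquad G_1:=\prod_{j:\,e_j=1}(T-\gamma_j)
\]
are $(n,\poly)$-bounded. For all but $\poly$ many primes $p$,
\[
\bigl|p^{1-m}N(p)-\rho_G(p)\bigr|\le\tfrac18\qquad\text{and}\qquad\bigl|p^{1-m}N_1(p)-\rho_{G_1}(p)\bigr|\le\tfrac18 .
\]
\end{lemma}

\begin{proof}
We first bound the coefficients of the $F_j$. Let $L$ be a Galois number field that contains all of them. Write $f=F_jQ$, so that $Q$ has leading coefficient $1$. At each finite place of $L$, the Gauss norm is multiplicative, it is at most $1$ on $f$, and it is at least $1$ on $Q$. So the coefficients of $F_j$ are algebraic integers. The Mahler measure $\Mea$ is multiplicative as well, and $\Mea(Q)\ge1$ by Jensen's formula, applied to one variable after the other. Hence $\Mea(F_j)\le\Mea(f)\le\|f\|_1\le2^{mn+\tau}$. Each coefficient of $F_j$ has modulus at most $2^{mn}\Mea(F_j)\le2^{2mn+\tau}$; see~\cite[Section~1.6]{BG}.

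The product of all differences $F_i-F_j$ with $i<j$ is a nonzero polynomial of degree at most $n^3$. So it does not vanish at some point $b\in\{0,\dots,n^3\}^m$. We put $\gamma_j:=F_j(b)$. These are distinct algebraic integers of modulus at most $2^{\poly}$, and they are permuted like the $F_j$. Conjugate factors have the same multiplicity, so $G$ and $G_1$ have integer coefficients.

For each $F_j$ of degree at least two, choose by~(N) a polynomial $\Phi_j$ with $\Phi_j(F_j)\ne0$, using the same one for conjugate factors. The product $W$ of all $\Phi_j(F_j)$ is Galois invariant. So it is a nonzero integer, and $\log|W|\le\poly$. We call $p$ \emph{good} if $p\nmid aW\Disc G$ and $p\ge56^2n^{12}$. All but $\poly$ many primes are good.

Fix a good $p$ and a prime ideal of $L$ above it, and denote reduction by a bar. Each $\bar F_j$ is absolutely irreducible. For degree at least two, this follows from $p\nmid W$, and for degree one from $p\nmid a$. The $\bar F_j$ have the same leading coefficient and take the distinct values $\bar\gamma_j$ at $b$, so no two of them are proportional. Thus the reduction of~(\ref{eq:absolute}) is the absolute factorization of $\bar f$. Frobenius permutes the $\bar F_j$, and it permutes the $\bar\gamma_j$ in the same way. Hence $\bar F_j$ is defined over $\FF_p$ if and only if $\bar\gamma_j\in\FF_p$. This holds for exactly $\rho_G(p)$ indices $j$, of which $\rho_{G_1}(p)$ have $e_j=1$.

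Let $Y\subseteq\FF_p^m$ be the set of points that are zeros of two different $\bar F_j$ or singular zeros of one of them. Since $p>n$, each $\bar F_j$ has a nonzero partial derivative, and this derivative is coprime to $\bar F_j$. So~(B) gives $|Y|\le n^4p^{m-2}$. A zero $z\in\FF_p^m\setminus Y$ of $\bar f$ is a zero of exactly one $\bar F_j$. This factor is defined over $\FF_p$, because $z$ is also a zero of its image under Frobenius. The gradient of $\bar f$ at $z$ is nonzero if and only if $e_j=1$. Summing~(W) over the factors defined over $\FF_p$, we obtain
\[
\bigl|N(p)-\rho_G(p)\,p^{m-1}\bigr|\le6n^6p^{m-3/2}+n|Y|\le7n^6p^{m-3/2}\le p^{m-1}/8 .
\]
Summing only over those with $e_j=1$ gives the same bound for $N_1(p)$ and $\rho_{G_1}(p)$.
\end{proof}

\subsection{The Circuits}

\begin{theorem}\label{thm:multi}
Consider the tasks of counting the distinct irreducible factors of $f$ over $\QQ$, of deciding irreducibility over $\QQ$, and of deciding absolute irreducibility.
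\begin{itemize}
\item[(a)] If $m$ is fixed and $f$ is given by its list of coefficients, these tasks are in $\TC$.
\item[(b)] If $m$ is part of the input and $f$ is given by its nonzero terms, with exponents in unary, they are in randomized $\TC$.
\end{itemize}
\end{theorem}

\begin{proof}
In both cases $m$, $n$ and $\tau$ are polynomial in the input length. Let $X$ be a sufficiently large fixed power of that length. Suppose that, for every $p\le X$, we know $p^{1-m}N(p)$ and $p^{1-m}N_1(p)$ up to an error of $1/4$. Round these estimates to the nearest integer and truncate them to $[0,n]$. Call the results $\nu(p)$ and $\nu_1(p)$. By Lemma~\ref{lem:multi}, they equal $\rho_G(p)$ and $\rho_{G_1}(p)$ for all but $\poly$ many primes.

By Theorem~\ref{thm:orbits}, the rounded averages of $\nu(p)$, $\nu_1(p)$ and $\nu(p)^2$ are, respectively, the number $r$ of distinct irreducible factors over $\QQ$, the number $r_1$ of those of multiplicity one, and the number $t$ of Galois orbits on pairs $(F_i,F_j)$. The polynomial $f$ is irreducible over $\QQ$ if and only if $r=r_1=1$. We have $t=1$ if and only if $s=1$, since the diagonal is a union of orbits. So $f$ is absolutely irreducible if and only if $r=r_1=t=1$.

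It remains to provide the estimates. As in Theorem~\ref{thm:tc0}, the values of $f$ and of its gradient at a point, reduced modulo $p$, are computable in $\TC$. In case~(a), we evaluate them at all $p^m\le X^m$ points and obtain the exact counts.

In case~(b), we use $64X^3$ independent random points for each $p$. Each coordinate is a random $\ell$-bit integer reduced modulo $p$, where $2^\ell\ge8mX^2$. The distribution of such a point is within statistical distance $mp/2^\ell\le1/(8X)$ of the uniform one. By Hoeffding's inequality, an observed frequency differs from its expectation by more than $1/(8X)$ with probability at most $2e^{-2X}$. There are at most $2X$ frequencies, and $4Xe^{-2X}<1/3$. So, with probability at least $2/3$, all frequencies are within $1/(4X)$ of $N(p)/p^m$ and $N_1(p)/p^m$, respectively. Multiplying them by $p$ gives the required estimates.
\end{proof}

\noindent\emph{Remark.} In part~(b), the polynomial is accessed only through evaluations at points chosen in advance. Hence the three tasks are in randomized $\NC$ for any representation in which $n$ and $\tau$ are polynomially bounded and in which $f$ and its gradient can be evaluated modulo small primes in $\NC$.

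\section{Finding the Factors for Abelian Galois Groups}\label{sec:abelian}

We return to a univariate polynomial $f$ as in~(\ref{eq:f}), and we keep the notation $M$, $\hat f$ and $G$ from Section~\ref{sec:roots}. Let $w_1,\dots,w_s$ be the roots of $G$, let $L$ be the splitting field, and let $\mathcal G:=\Gal(L/\QQ)$. If $\mathcal G$ is abelian, each Frobenius element acts on all roots through one rational function, and this function can be recovered by Hensel lifting. The Frobenius elements of small primes then connect all conjugate roots.

Let $R:=\ZZ[T]/(G)$ and $P:=(\tau+3)s+2$. For a prime $p\nmid\Disc G$, the element $G'(T)$ is a unit in $R/pR$. In that ring, $G(T^p)=G(T)^p=0$, and $G'(T^p)=G'(T)^p$ is a unit. By Hensel's lemma, there is a unique $y_p\in R/p^PR$ with $G(y_p)=0$ and $y_p\equiv T^p\pmod p$.

\begin{algorithm}[t]
\DontPrintSemicolon
\SetKwInOut{Input}{Input}\SetKwInOut{Output}{Output}
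\Input{A polynomial $f$ as in~(\ref{eq:f}).}
\Output{The distinct irreducible factors of $f$ over $\QQ$ if its Galois group is abelian, and \textsc{Failure} otherwise.}
\BlankLine
Compute $G=\hat f/\gcd(\hat f,\hat f')$, $\Disc G$, and approximations of $w_1,\dots,w_s$.\;
\ForEach{prime $p\le M^{C_0}$ with $p\nmid\Disc G$, in parallel}{
  Compute $y_p$. Let $h_p\in\ZZ[T]$ be the representative of $G'(T)\,y_p$ with degree less than $s$ and coefficients in $(-p^P/2,\,p^P/2]$.\;
  For each $i$, find $j$ with $h_p(w_i)=G'(w_i)\,w_j$, and join $i$ and $j$ by an edge. If there is no such $j$ for some $i$, \Return \textsc{Failure}.\label{line:test}\;
}
\ForEach{connected component $I$ of the resulting graph, in parallel}{
  Compute $g_I:=\prod_{i\in I}(T-w_i)$ by rounding, and \Return $g_I(ax)$.\;
}
\caption{\textsc{AbelianFactor}}\label{alg:abelian}
\end{algorithm}

\begin{lemma}\label{lem:pass}
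If $\mathcal G$ is abelian, Algorithm~\ref{alg:abelian} does not return \textsc{Failure}.
\end{lemma}

\begin{proof}
Let $p\nmid\Disc G$, let $\PP$ be a prime ideal of $L$ above $p$, and let $\sigma\in\mathcal G$ be its Frobenius element. Consider
\[
H(T):=\sum_{i=1}^s\sigma(w_i)\,\frac{G(T)}{T-w_i}.
\]
Its coefficients are algebraic integers, and they are invariant under $\mathcal G$ because $\sigma$ is central. So $H\in\ZZ[T]$. The coefficients have modulus at most $s\cdot2^{\tau+1}(1+2^{\tau+1})^{s-1}\le2^{(\tau+3)s}<p^P/2$, and $H(w_i)=G'(w_i)\,\sigma(w_i)$ for all $i$.

The element $y:=H/G'$ of $R\otimes\ZZ_{(p)}$ takes the value $\sigma(w_i)$ at $w_i$, so $G(y)=0$. Modulo $\PP$, the elements $y$ and $T^p$ agree at the $s$ distinct reductions of the $w_i$. Hence $y\equiv T^p\pmod p$. By uniqueness, $y$ reduces to $y_p$ modulo $p^P$. Thus $h_p=H$, and the test in Line~\ref{line:test} succeeds.
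\end{proof}

\begin{lemma}\label{lem:components}
If Algorithm~\ref{alg:abelian} does not return \textsc{Failure}, then $\mathcal G$ is abelian, and the connected components of the graph are the orbits of $\mathcal G$.
\end{lemma}

\begin{proof}
Let $p$ be one of the primes used, and let $\sigma$ be the Frobenius element of a prime ideal $\PP$ above $p$. If $h_p(w_i)=G'(w_i)w_j$, then $w_j\equiv w_i^p\equiv\sigma(w_i)\pmod\PP$, because $h_p\equiv G'\cdot T^p$ in $R/pR$ and $G'(w_i)\notin\PP$. The roots are distinct modulo $\PP$, so $w_j=\sigma(w_i)$. Hence $\sigma(w_i)=h_p(w_i)/G'(w_i)$ for all $i$. As $h_p/G'$ has rational coefficients, $\sigma$ commutes with every element of $\mathcal G$.

Let $\Gamma$ be the central subgroup generated by these Frobenius elements. Its orbits are the connected components of the graph. Fix $i$, let $\mathcal H$ be the stabilizer of $w_i$ in $\mathcal G$, and let $K\subseteq\QQ(w_i)$ be the fixed field of $\Gamma\mathcal H$. The group $\Gamma$ acts trivially on the cosets of $\Gamma\mathcal H$. So every prime $p\le M^{C_0}$ with $p\nmid\Disc G$ splits completely in $K$. We have $n_K\le M$, and $d_K$ divides $d_{\QQ(w_i)}$ and hence $\Disc G$. By~(\ref{eq:disc}), both $\ln d_K$ and the number of excluded primes are at most $M$. Corollary~\ref{cor:nonsplit} now gives $K=\QQ$, that is, $\Gamma\mathcal H=\mathcal G$.

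Thus $\Gamma$ is transitive on the $\mathcal G$-orbit of $w_i$. A transitive abelian permutation group is its own centralizer in the symmetric group. So $\mathcal G$ acts on each orbit as an abelian group, and therefore $\mathcal G$ is abelian.
\end{proof}

\begin{theorem}\label{thm:abelian}
Algorithm~\ref{alg:abelian} is correct, and it can be implemented in $\NC$.
\end{theorem}

\begin{proof}
Correctness follows from Lemmas~\ref{lem:pass} and~\ref{lem:components}. Determinants and polynomial greatest common divisors are in $\NC$~\cite{BGH}. Here, the monic greatest common divisor has integer coefficients, so it is obtained from a subresultant by exact division. Approximating the roots of $G$ to polynomially many bits is in $\NC$~\cite{Neff}.

To compute $y_p$, we first find the inverse $u$ of $G'(T^p)$ in $R/pR$ by linear algebra over the small field $\FF_p$. Starting from $y=T^p$, we then repeat the two updates
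\[
y\leftarrow y-u\,G(y),\qquad u\leftarrow u\,\bigl(2-u\,G'(y)\bigr)
\]
in $R/p^PR$. Each round doubles the $p$-adic precision, so $O(\log P)$ rounds suffice, and each round is in $\NC$.

The number $h_p(w_i)-G'(w_i)w_j$ is an algebraic integer of degree at most $s^2$. All its conjugates have modulus at most $2^\Lambda$, with $\Lambda$ polynomial in $n$ and $\tau$. So it is either zero or of modulus at least $2^{-\Lambda s^2}$, and the test in Line~\ref{line:test} can be decided from approximations to polynomially many bits. Connected components are computable in $\NC$. Finally, each $g_I$ has integer coefficients, so such approximations determine it by rounding.
\end{proof}

The multiplicities of the factors follow by trial divisions, carried out in parallel. The factors $g_I(ax)$ need not be primitive, since removing their content would be an integer gcd computation.

\section{Conclusion}\label{sec:conclusion}

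We have shown that irreducibility over $\QQ$ is complete for $\TC$, and that the number of irreducible factors can be computed in the same class. The result concerns depth and space only. The exponent of the circuit size is proportional to $1/(1-\theta)$, and we make no claim of practical efficiency.

The main remaining question is whether the factors of an arbitrary integer polynomial can be found in $\NC$. Factorization patterns modulo primes are not enough for this, since they do not even determine the degrees of the factors. For example, the polynomials
\[
(x^2-2)(x^2-3)(x^2-6)\qquad\text{and}\qquad x(x-1)(x^4-10x^2+1)
\]
have the same pattern modulo every prime $p>3$. Both split into linear factors if $2$ and $3$ are squares modulo $p$, and otherwise both have two linear and two quadratic factors. Algorithm~\ref{alg:abelian} goes beyond patterns by lifting the Frobenius maps themselves, but this step needs Frobenius elements that are central. It would be interesting to extend it to solvable Galois groups, and to remove the randomness from Theorem~\ref{thm:multi}(b).

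\begin{thebibliography}{99}

\bibitem{AK} V.~Acciaro and J.~Kl\"uners.
\newblock Computing automorphisms of abelian number fields.
\newblock {\em Mathematics of Computation}, 68:1179--1186, 1999.

\bibitem{AW} R.~Andrews and A.~Wigderson.
\newblock Constant-depth arithmetic circuits for linear algebra problems.
\newblock arXiv:2404.10839, 2024.

\bibitem{BCGW} C.~Bajaj, J.~Canny, T.~Garrity, and J.~Warren.
\newblock Factoring rational polynomials over the complex numbers.
\newblock {\em SIAM Journal on Computing}, 22:318--331, 1993.

\bibitem{BG} E.~Bombieri and W.~Gubler.
\newblock {\em Heights in Diophantine Geometry}.
\newblock Cambridge University Press, 2006.

\bibitem{BGH} A.~Borodin, J.~von zur Gathen, and J.~Hopcroft.
\newblock Fast parallel matrix and GCD computations.
\newblock {\em Information and Control}, 52:241--256, 1982.

\bibitem{CM} A.~Cafure and G.~Matera.
\newblock Improved explicit estimates on the number of solutions of equations over a finite field.
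\newblock {\em Finite Fields and Their Applications}, 12:155--185, 2006.

\bibitem{Cam} P.~J. Cameron.
\newblock {\em Permutation Groups}.
\newblock Cambridge University Press, 1999.

\bibitem{CGHN} Y.~Cao, X.-S. Gao, Q.-L. Huang, and J.~Nie.
\newblock Irreducibility testing of sparse polynomials over integers is NP-hard and probabilistic polynomial time.
\newblock arXiv:2610.37179, 2026.

\bibitem{CT} Cureton and Thorner.
\newblock Preprint, 2026. Theorem~1.1 and Corollary~1.2, as quoted in~\cite{Liu}; see also~\cite{FSW}.

\bibitem{FSW} C.~Frei, E.~Sofos, and M.~Widmer.
\newblock Some applications of the quasi-Riemann hypothesis to class groups and small generators of number fields.
\newblock arXiv:2610.18491, 2026.

\bibitem{GOS} A.~Garg, R.~Oliveira, and N.~Saxena.
\newblock Primes via zeros: Interactive proofs for testing primality of natural classes of ideals.
\newblock arXiv:2503.20071, 2025.

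\bibitem{vzG} J.~von zur Gathen.
\newblock Irreducibility of multivariate polynomials.
\newblock {\em Journal of Computer and System Sciences}, 31:225--264, 1985.

\bibitem{GHR} R.~Greenlaw, H.~J. Hoover, and W.~L. Ruzzo.
\newblock {\em Limits to Parallel Computation: P-Completeness Theory}.
\newblock Oxford University Press, 1995.

\bibitem{HAB} W.~Hesse, E.~Allender, and D.~A.~M. Barrington.
\newblock Uniform constant-depth threshold circuits for division and iterated multiplication.
\newblock {\em Journal of Computer and System Sciences}, 65:695--716, 2002.

\bibitem{Kal85} E.~Kaltofen.
\newblock Fast parallel absolute irreducibility testing.
\newblock {\em Journal of Symbolic Computation}, 1:57--67, 1985.

\bibitem{Kal95} E.~Kaltofen.
\newblock Effective Noether irreducibility forms and applications.
\newblock {\em Journal of Computer and System Sciences}, 50:274--295, 1995.

\bibitem{Koi} P.~Koiran.
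\newblock Hilbert's Nullstellensatz is in the polynomial hierarchy.
\newblock {\em Journal of Complexity}, 12:273--286, 1996.

\bibitem{LO} J.~C. Lagarias and A.~M. Odlyzko.
\newblock Effective versions of the Chebotarev density theorem.
\newblock In {\em Algebraic Number Fields}, pages 409--464. Academic Press, 1977.

\bibitem{LLL} A.~K. Lenstra, H.~W. Lenstra, Jr., and L.~Lov\'asz.
\newblock Factoring polynomials with rational coefficients.
\newblock {\em Mathematische Annalen}, 261:515--534, 1982.

\bibitem{Len} H.~W. Lenstra, Jr.
\newblock Algorithms in algebraic number theory.
\newblock {\em Bulletin of the American Mathematical Society}, 26:211--244, 1992.

\bibitem{Liu} B.~Liu.
\newblock Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis.
\newblock arXiv:2610.26835, 2026.

\bibitem{Neff} C.~A. Neff.
\newblock Specified precision polynomial root isolation is in NC.
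\newblock {\em Journal of Computer and System Sciences}, 48:429--463, 1994.

\bibitem{OAI} OpenAI.
\newblock The Quasi-Riemann Hypothesis: A zero-free half-plane $\Re s>7/8$.
\newblock Preprint, \url{https://github.com/openai/math}, 2026.

\bibitem{Roj} J.~M. Rojas.
\newblock Dedekind zeta functions and the complexity of Hilbert's Nullstellensatz.
\newblock arXiv:math/0301111, 2003.

\bibitem{Wei} P.~J. Weinberger.
\newblock Finding the number of factors of a polynomial.
\newblock {\em Journal of Algorithms}, 5:180--186, 1984.

\end{thebibliography}

\appendix
\section{Proof of the Prime Ideal Theorem}\label{app:pit}

\begin{lemma}[Restatement of Lemma~\ref{lem:pit}]
There is a constant $c$ such that, for every number field $K$ and every $X\ge2$, we have $|\pi_K(X)-\pi(X)|\le c\,(n_K+\ln d_K)\,X^{1-\delta}$.
\end{lemma}

\begin{proof}
Put $\Lambda_K:=n_K+\ln d_K$ and $\sigma:=(1+\theta)/2$. All implied constants depend on $\theta$ only. We use two unconditional estimates from~\cite[Lemmas~5.4 and~5.6]{LO}. First, $\zeta_K$ has $O(\Lambda_K\ln(|t|+2))$ non-trivial zeros $\rho$ with $|\Im\rho-t|\le1$. Second, for $1/2\le\Re s\le2$ and $t=\Im s$,
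\[
\frac{\zeta_K'}{\zeta_K}(s)+\frac1{s-1}=\sum_{|\Im\rho-t|\le1}\frac1{s-\rho}+O\bigl(\Lambda_K\ln(|t|+2)\bigr).
\]
If $\Re s\ge\sigma$, then $|s-\rho|\ge\sigma-\theta$ for all $\rho$ by Theorem~\ref{thm:zerofree}. So the left side is $O(\Lambda_K\ln(|t|+2))$ in the strip $\sigma\le\Re s\le2$.

Let $\psi_K(X):=\sum_{N\pp^k\le X}\ln N\pp$, where $\pp$ runs over the prime ideals of $K$ and $k\ge1$. For $X\ge1$, Mellin inversion gives
\[
\Psi(X):=\int_1^X\psi_K(u)\,du=\frac1{2\pi i}\int_{\Re s=2}-\frac{\zeta_K'}{\zeta_K}(s)\,\frac{X^{s+1}}{s(s+1)}\,ds .
\]
The above bound allows us to move the line of integration to $\Re s=\sigma$, and the new integral converges absolutely. The only pole that we pass is $s=1$. Hence
\[
\Psi(X)=X^2/2+O(\Lambda_KX^{1+\sigma}).
\]
Now let $X\ge2$ and $\eta:=X^{1-\delta}/2$. Since $\psi_K$ is non-decreasing,
\[
\frac{\Psi(X)-\Psi(X-\eta)}{\eta}\le\psi_K(X)\le\frac{\Psi(X+\eta)-\Psi(X)}{\eta}.
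\]
As $1+\sigma=2(1-\delta)$, this yields $\psi_K(X)=X+O(\Lambda_KX^{1-\delta})$.

Put $\Pi_K(X):=\sum_{N\pp^k\le X}1/k$. By partial summation,
\[
\Pi_K(X)=\frac{\psi_K(X)}{\ln X}+\int_2^X\frac{\psi_K(u)}{u\ln^2u}\,du .
\]
Subtracting the same identity for $\QQ$, we obtain $\Pi_K(X)-\Pi_\QQ(X)=O(\Lambda_KX^{1-\delta})$. The terms of $\Pi_K(X)$ in which $N\pp^k$ is a prime add up to $\pi_K(X)$. In every other term, $\pp$ lies above a prime $p\le\sqrt X$ and $k\le\log X$. These terms contribute at most $n_K\sqrt X\log X$, which is $O(\Lambda_KX^{1-\delta})$ because $\delta\le1/8$. The same holds for $\QQ$, and the claim follows.
\end{proof}

\end{document}
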